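\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\h}{\hbar}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{KAM tori as spectral invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an unlabelled list of eigenvalues determines the classical
dynamics on invariant sets of positive measure. Two isospectral
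semi-classical wells, one of which has a generic Birkhoff canonical form,
are symplectically conjugate outside a set of volume $O(E^\infty)$ in
$\{H\le E\}$. If non-degenerate KAM tori fill fractions $\mu$ and $\wt\mu$ of
the phase spaces of two isospectral Riemannian manifolds, then a fraction
at least $\mu+\wt\mu-1$ is common to both, up to finite covers. The spectrum
of any nearly circular plane domain determines Mather's $\beta$-function at
most rotation numbers. The last two results rest on the determinant method
of Diophantine geometry.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a manifold of dimension $n\ge2$. By a \emph{well} we mean a
self-adjoint semi-classical $\Psi$DO, $\hat H$, on $M$ of the kind studied by
Guillemin, Paul and Uribe in \cite{GPU}. Its principal symbol, $H$, has a
non-degenerate minimum, with value $0$, and is bounded away from $0$ outside
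every neighborhood of that point. Its subprincipal symbol vanishes at the
minimum. Below some $E_0>0$ the spectrum consists of eigenvalues
$E_1(\h)\le E_2(\h)\le\cdots$. We call two wells \emph{isospectral} if these
eigenvalues agree modulo $O(\h^\infty)$, uniformly below some $E_0$.

If the frequencies $u_1,\dots,u_n$ at the minimum are rationally independent,
the Taylor series of $H$ can be brought to the Birkhoff canonical form
\begin{equation}\label{bnf}
B_1(I)+B_2(I)+\cdots,\qquad B_1=u\cdot I,\qquad I_j=\tfrac12(x_j^2+\xi_j^2),
\end{equation}
with $B_j$ homogeneous of degree $j$. The theorem of \cite{GPU} (see also
\cite{C2}) is that (\ref{bnf}) is a spectral invariant. This is information
about a single point of phase space, and one would like to know how much of
the actual flow the spectrum determines. Our first answer is the following.
Throughout, \emph{flat} means vanishing to infinite order.

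\begin{theorem}\label{Well}
Let $\hat H$ be a well with rationally independent frequencies. Assume that
the quadratic form $B_2$ is non-degenerate and that, for some $m$, the map
$(B_1,\dots,B_m)$ is an injective immersion of $[0,\infty)^n\setminus\{0\}$.
Let $\wt H$ be the principal symbol of any well isospectral to $\hat H$.
Then there are a symplectomorphism $\kappa$ between neighborhoods of the two
minima, and a union $\cK$ of invariant Lagrangian tori of $H$, such that
\[
\wt H\circ\kappa-H\ \text{ is flat on }\cK,\qquad
\Vol\bigl(\{H\le E\}\setminus\cK\bigr)=O(E^\infty).
\]
\end{theorem}

The last hypothesis says that $(B_2,\dots,B_m)$ embeds the simplex
$\{I\ge0,\ u\cdot I=1\}$. For $m=2n$ this is an open and dense condition. In
\S\ref{sec:example} we show that $\cK$ cannot in general be replaced by a
neighborhood of the minimum.

The proof of Theorem \ref{Well} uses the motion of the eigenvalues as $\h$
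varies. For a Laplacian there is no such parameter, and our main result is
that one can do without it. Let $M$ be a closed Riemannian manifold. A
\emph{KAM family} in $T^*M$ consists of an open convex cone
$\Gamma\subset\bbR^n\setminus0$, a homogeneous symplectic embedding
$\chi:\bbT^n\times\Gamma\to T^*M\setminus0$, a subcone $\cC\subset\Gamma$ with
compact base, and a smooth function $F>0$ on $\Gamma$, homogeneous of degree
one and with Hessian of rank $n-1$, such that
\[
|\xi|\circ\chi-F\ \text{ is flat on }\bbT^n\times\cC,\qquad
|\nu\cdot\nabla F|\ge\gamma|\nu|^{-\tau}\ \text{ on }\cC
\quad(\nu\in\bbZ^n\setminus0)
\]
for some $\gamma,\tau>0$. This is the structure that the KAM theorem
produces \cite{Poe,La}. The Taylor series of $F$ at $x\in\cC$ is the Birkhoff
canonical form of the geodesic flow at the torus $\chi(\bbT^n\times\{x\})$. A
\emph{KAM set} is a disjoint union of the tori of finitely many families. Its
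\emph{measure} is the fraction of the unit cosphere bundle that it fills.

Tori $x\in\cC$ and $y\in\wt\cC$ of two families are \emph{commensurable} if,
for some $A\in GL_n(\bbQ)$, we have $y=Ax$ and $F-\wt F\circ A$ is flat at $x$.
On finite covers of neighborhoods of such tori, the two flows are
symplectically conjugate to infinite order. We call the torus $x$
\emph{non-degenerate} if the following hold.
\begin{enumerate}
\item[(N1)] For some $r$, the $r$-jet of $F$ at $x$ is not a limit of $r$-jets
of functions that are constant to order $r$ along a regular arc, through $x$,
of an algebraic curve of degree $\le d_n$. Here $d_n$ is a constant depending
only on $n$, fixed in \S\ref{sec:det}.
\item[(N2)] If $w$ is not a multiple of $x$ and $a,b\in\bbR^n$ are not both
zero, the function $(a+tb)\cdot\nabla F(x+tw)$ is not flat at $t=0$.
\end{enumerate}
The curves in (N1) and the triples $(w,a,b)$ depend on finitely many
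parameters, so these conditions exclude a set of Taylor series of infinite
codimension.

\begin{theorem}\label{Main}
Let $M$ and $\wt M$ be closed Riemannian manifolds with the same Laplace
spectrum. Let $\cK$ and $\wt\cK$ be KAM sets for them, of measures $\mu$ and
$\wt\mu$, and assume that almost every torus of $\wt\cK$ is non-degenerate.
Then the tori of $\cK$ that are commensurable with a torus of $\wt\cK$ form a
set of measure at least $\mu+\wt\mu-1$.
\end{theorem}

The two metrics need not be close to each other. For plane domains near
the disk the hypotheses can be checked, the finite covers disappear, and
nothing has to be assumed about the second domain. Recall that Mather's
function $\beta_\Omega$ of a strictly convex domain is the continuous function
on $[0,\frac12]$ for which $-q\,\beta_\Omega(p/q)$ is the maximal length of a
periodic billiard orbit with $q$ reflections and winding number $p$. It
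encodes the marked length spectrum.

\begin{theorem}\label{Drum}
For each $\delta>0$ the disk has a $C^\infty$ neighborhood with the following
property. Let $\Omega$ belong to it, and let $\wt\Omega$ be any bounded smooth
plane domain with the same Dirichlet spectrum, or the same Neumann spectrum.
Then $\wt\Omega$ is strictly convex, and there is a set
$\mathcal W\subset(0,\frac12)$ of measure greater than $\frac12-\delta$ such that
\[
\beta_\Omega=\beta_{\wt\Omega}\quad\text{on }\mathcal W.
\]
Both billiard maps have a smooth invariant curve for each rotation number in
$\mathcal W$, and a single symplectomorphism between two annuli conjugates the
maps to infinite order along all these curves.
\end{theorem}

These results belong to a line of work in which canonical forms are recovered
from a trace formula: at a closed orbit in \cite{Gu,Z1,ISZ}, at a minimum in
\cite{GU,GPU}, and at the boundary of a convex domain in \cite{MM}. All these
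sets have measure zero. In the integrable case, Zelditch \cite{Z2} recovered
the global canonical form within a class of analytic surfaces of revolution.
Hezari and Zelditch \cite{HZ} showed that, for nearly circular domains, the
lengths of the orbits of rotation number $1/q$ are spectral invariants. On
the other hand, isospectral manifolds need not have conjugate flows
\cite{Sc}, and Sunada's examples \cite{Su} make finite covers natural in
Theorem \ref{Main}.

It has been known since the work of Lazutkin and Colin de Verdi\`ere
\cite{La,C1,Po} that KAM tori account for a positive proportion of the
eigenvalues. The obstacle to an inverse result is that eigenvalues do not come
with their quantum numbers. Popov and Topalov \cite{PT1,PT2} proved that
$\beta$ is constant at KAM frequencies along isospectral \emph{deformations},
where the quantum numbers can be followed by continuity. Hall \cite{Ha}
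isolated the contribution of one torus by means of a non-selfadjoint
perturbation. We know of no earlier result on the KAM tori of a \emph{pair} of
isospectral, self-adjoint, non-integrable operators. Equality of two
$\beta$-functions on a set of KAM frequencies of positive measure is the
hypothesis of the recent continuation theorem of \cite{FKT}.

Our arguments recover the quantum numbers. By counting, many Bohr--Sommerfeld
values of the two operators must coincide. We prove that almost all such
coincidences lie on the graphs of finitely many Lipschitz maps, and integrality
then forces these maps to be rational. For wells the first step is done by
varying $\h$; a parameter is used to separate quasi-eigenvalues in a similar
way in \cite{GH}. For a single operator we adapt the method of Bombieri--Pila
\cite{BP} and Pila--Wilkie \cite{PW} to smooth functions and approximate
solutions. We have no control over the eigenvalues that do not come from KAM
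tori. For this reason Theorem \ref{Main} is empty when $\mu+\wt\mu\le1$, and we
do not prove that \emph{every} KAM torus is determined.

\section{Canonical forms along KAM tori}

This section collects standard material. Let $H$ be the principal symbol of a
self-adjoint operator $\hat H$. A \emph{canonical form along $X$} consists of a
convex open set $D\subset\bbR^n$, a compact set $X\subset D$, a function
$K\in C^\infty(D)$, and an embedding $\chi:\bbT^n\times D\to T^*M$, such that
$\chi^*(\xi\,dx)-I\,d\theta$ is exact, $H\circ\chi-K$ is flat on
$\bbT^n\times X$, and $|\nu\cdot\nabla K|\ge\gamma|\nu|^{-\tau}$ on $X$. Put
\[
\Lambda_\h(X)=\{k\in\bbZ^n:\ \dist(\h k,X)\le2n\h\}.
\]
Since $X$ is compact, $\h^n\#\Lambda_\h(X)$ tends to its Lebesgue measure,
$|X|$.

\begin{proposition}[\cite{C1,La,Po}]\label{quasi}
Assume that the spectrum of $\hat H$ is discrete near $K(X)$. There is a real
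function $F_\h(x)$, smooth in $(x,\h)$ near $X\times\{0\}$ and equal to $K$ at
$\h=0$, and an injection $k\mapsto j(k)$ defined on $\Lambda_\h(X)$, such that
\[
E_{j(k)}(\h)=F_\h(\h k)+O(\h^\infty)
\]
uniformly in $k$. For finitely many disjoint families of tori, the injections
can be chosen to have disjoint images.
\end{proposition}

\begin{proof}
We recall the construction. Quantize $\chi$ by a microlocally unitary Fourier
integral operator, defined on the span of the functions
$e^{i(k+\vartheta)\cdot\theta}$, where $4\vartheta$ is the Maslov class. It
transforms $\hat H$ into an operator with symbol
$H\circ\chi+\sum_{j\ge1}\h^jq_j(\theta,I)$. Let $\zeta$ be smooth, zero near
$0$, and one outside $[-\frac12,\frac12]$. If
$q=\sum q_\nu(I)e^{i\nu\cdot\theta}$ is smooth, so is
\[
a=\sum_{\nu\ne0}\zeta\bigl(\gamma^{-1}|\nu|^\tau\,\nu\cdot\nabla K\bigr)\,
\frac{q_\nu\,e^{i\nu\cdot\theta}}{i\,\nu\cdot\nabla K},
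\]
and $q-\nabla K\cdot\partial_\theta a$ is a function of $I$ modulo a function
flat on $\bbT^n\times X$. Successive conjugations by operators
$\exp(i\h^{j-1}\hat a)$, followed by a Borel summation, therefore reduce the
symbol to a smooth function $K(I,\h)$ plus terms flat on $\bbT^n\times X$. For
$k\in\Lambda_\h(X)$ these terms contribute $O(\h^\infty)$ when applied to
$e^{i(k+\vartheta)\cdot\theta}$.

Set $F_\h(x)=K(x+\h\vartheta,\h)$. We have obtained $O(\h^{-n})$ quasimodes,
orthonormal modulo $O(\h^\infty)$; those of disjoint families have disjoint
microsupports. A self-adjoint perturbation of norm $O(\h^\infty)$ turns the
numbers $F_\h(\h k)$ into exact eigenvalues, with multiplicity, and the min-max
principle gives the injection.
\end{proof}

\begin{proposition}\label{kam}
Let $\hat H$ be a well with rationally independent frequencies and
non-degenerate $B_2$. There are a symplectic chart $\chi$ centered at the
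minimum, a smooth function $K(I)$ with Taylor series (\ref{bnf}), and a set
$\cA\subset(0,\infty)^n$ with $\cA\cup\{0\}$ closed, such that $(\chi,K)$ is, in
polar coordinates, a canonical form along every compact subset of $\cA$, and
\begin{equation}\label{small}
\bigl|\{I\ge0:\ |I|\le E\}\setminus\cA\bigr|=O(E^\infty).
\end{equation}
\end{proposition}

\begin{proof}
We use P\"oschel's theorem \cite{Poe} in the following form. Let $H_0(J)$ be
analytic on a fixed complex neighborhood of a ball, with injective gradient and
with fixed bounds on its Hessian and the inverse Hessian. For each $l$ there
is an $a$ with this property. If $R$ is smooth and
$\epsilon=\gamma^{-a}\|R\|_{C^a}$ is small, then $H_0+R$ has a canonical form,
with $\tau=n$, along a set whose complement in the ball has measure
$O(\gamma)$. The generating function of the transformation, and the difference
between the canonical form and $H_0$, are $O(\epsilon)$ in $C^l$.

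By the theorems of Birkhoff and Borel we may assume that $H-K^0(I)$ is flat at
the origin, for a smooth $K^0$. For $E=2^{-j}$ put $I=EJ$, and consider
$E^{-2}H$ on the shell $\{J\ge0,\ 1\le u\cdot J\le2\}$. Let $\gamma=E^l$. Take
for $H_0$ the rescaled Taylor polynomial of $K^0$ of degree $L$, and for $R$
the remainder, cut off at distance $\gamma$ from the boundary of the shell.
Taking $L$ large makes $\epsilon$ smaller than any prescribed power of $E$.

Now cut off the generating function, and the difference between the canonical
form and $E^{-2}K^0$, at distance $\gamma$ from the boundary of the shell.
Discard the tori within $O(\gamma)$ of that boundary. Let $l$ and $L$ tend to
infinity slowly as $E\to0$. The corrections made on different shells have
disjoint supports, and they are $O(E^\infty)$ with all their derivatives. They
therefore fit together into smooth $\chi$ and $K$. Since $\gamma=O(E^\infty)$,
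we get (\ref{small}).
\end{proof}

\section{Coincidences}\label{sec:coin}

Let $X,Y\subset\bbR^n$ be compact. Let $F_\h(x)$ and $G_\h(y)$ be real, and
smooth in all variables near $X\times\{0\}$ and $Y\times\{0\}$. We write $F$
and $G$ for their values at $\h=0$. Given $N\ge2$, an \emph{$N$-coincidence} is
a pair $(k,l)\in\Lambda_\h(X)\times\Lambda_\h(Y)$ with
\[
|F_\h(\h k)-G_\h(\h l)|\le\h^N .
\]
We then call $l$ a \emph{partner} of $k$. In the next two lemmas $\h$ runs
through a sequence tending to zero, and $\cP_\h$ is a set of $N$-coincidences.

\begin{lemma}\label{rational}
Suppose that $\#\cP_\h\ge c\h^{-n}$ with $c>0$, and that $|l-l'|\le C|k-k'|$
for all $(k,l),(k',l')\in\cP_\h$. Then there are $x\in X$, $y\in Y$ and a
rational matrix $A$ with
\begin{equation}\label{comm}
F(x)=G(y),\qquad\nabla F(x)=A^T\nabla G(y).
\end{equation}
\end{lemma}

\begin{proof}
Each $k$ occurs at most once. So, for a large fixed $L$, some cube of $L^n$
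lattice points contains more than $L^{n-1}$ of the $k$'s. These do not lie in a
hyperplane. Hence $\cP_\h$ contains pairs $(k,l)$ and $(k+a_i,l+b_i)$,
$1\le i\le n$, where the $a_i$ are linearly independent and all $a_i,b_i$ are
bounded. Along a subsequence the $a_i,b_i$ are constant and
$(\h k,\h l)\to(x,y)$. Taking difference quotients, we get
$a_i\cdot\nabla F(x)=b_i\cdot\nabla G(y)$. Define $A$ by $Aa_i=b_i$.
\end{proof}

\begin{lemma}\label{identity}
Suppose that all but $(\eta+o(1))\h^{-n}$ of the $k\in\Lambda_\h(X)$ occur in
$\cP_\h$, and that $l'-l=k'-k$ whenever $(k,l),(k',l')\in\cP_\h$ and
$|k'-k|=1$. Then for all $x\in X$ outside a set of measure at most
$(n+1)\eta$ there is a $y\in Y$ with $\nabla F(x)=\nabla G(y)$, such that $(x,y)$
is a limit of points $(\h k,\h l)$ with $(k,l)\in\cP_\h$.
\end{lemma}

\begin{proof}
Let $k$ be the integer part of $x/\h$. The set of $x\in X$ for which
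$k,k+e_1,\dots,k+e_n$ all occur in $\cP_\h$ has measure at least
$|X|-(n+1)\eta-o(1)$. By Fatou's lemma, the set of $x$ for which this happens
infinitely often has measure at least $|X|-(n+1)\eta$. For such an $x$ the
partners are $l,l+e_1,\dots,l+e_n$, and we pass to the limit as before.
\end{proof}

We will verify the last hypothesis in the following way. Suppose that $R-\id$
and $\wt R-\id$ are $\frac19$-Lipschitz, that
\begin{equation}\label{lip}
R(p)=\wt R(q)+O(\h^2),\qquad R(p')=\wt R(q')+O(\h^2),
\end{equation}
and that $|p'-p|=\h$. Then $|q'-q|\le\frac54\h+O(\h^2)$, and so
\begin{equation}\label{lip2}
|(q'-q)-(p'-p)|\le\tfrac14\h+O(\h^2)<\h .
\end{equation}

Finally, first-order agreement will give agreement to all orders.

\begin{lemma}\label{legendre}
Let $K$ and $\wt K$ be smooth functions with invertible Hessians. For almost
every $x$ the following holds. If
\[
\nabla K(x)=\nabla\wt K(y)\quad\text{and}\quad
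x\cdot\nabla K(x)-K(x)=y\cdot\nabla\wt K(y)-\wt K(y),
\]
then $y=x$ and $K-\wt K$ is flat at $x$.
\end{lemma}

\begin{proof}
Cover the domains by countably many open sets on which the gradients are
diffeomorphisms. Let $L,\wt L$ be the Legendre transforms on a pair of these
sets. The hypothesis says that $p=\nabla K(x)$ is a zero of $L-\wt L$. A smooth
function is flat at every density point of its zero set. At such a point
$x=\nabla L(p)=\nabla\wt L(p)=y$, and the inverse transforms have the same
Taylor series.
\end{proof}

\section{The proof of Theorem \ref{Well}}

We keep the notation of \S\ref{sec:coin} and put
$\cD=x\cdot\partial_x+\h\partial_\h$.

\begin{proposition}\label{tangent}
Given $m$, let $N>2+m(2n+2)$. There is a sequence $\h\to0$ along which every
$N$-coincidence satisfies
\[
(\cD^jF_\h)(\h k)=(\cD^jG_\h)(\h l)+O(\h^2),\qquad0\le j\le m.
\]
\end{proposition}

\begin{proof}
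Fix a small $\h_0$ and let $\h=\h_0e^t$, $0\le t\le1$. For fixed $(k,l)$ put
$g(t)=F_\h(\h k)-G_\h(\h l)$. The differences to be estimated are the
derivatives $g^{(j)}(t)$. All derivatives of $g$ are uniformly bounded while
$\h k$ and $\h l$ stay near $X$ and $Y$.

Call $t$ \emph{bad} for $(k,l)$ if this pair is an $N$-coincidence at time $t$
and $|g^{(j)}(t)|\ge\h_0^2$ for some $1\le j\le m$. Divide $[0,1]$ into
intervals of length $c\h_0^2$, with $c$ small. On an interval that contains a
bad time, $|g^{(j)}|\ge\h_0^2/2$ throughout. By the usual sublevel set
estimate, the part of it where $|g|\le\h^N$ has measure $O(\h_0^{(N-2)/m})$.
There are $O(\h_0^{-2})$ intervals and $O(\h_0^{-2n})$ pairs. So the total
measure of the bad times tends to zero with $\h_0$, and some $t$ is not bad for
any pair.
\end{proof}

We now prove the theorem. By the harmonic approximation, the limits of
$E_j(\h)/\h$ are the numbers $u\cdot(k+\frac12)$, $k\in\bbZ_{\ge0}^n$, and these
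determine the frequencies. So the second well has the same frequencies and, by
\cite{GPU}, the same series (\ref{bnf}). Let $(\chi,K,\cA)$ and
$(\wt\chi,\wt K,\wt\cA)$ be given by Proposition \ref{kam}. For a small fixed
$E$ put
\[
X=\cA\cap\{E\le K\le2E\},\qquad Y=\wt\cA\cap\{E\le\wt K\le2E\}.
\]
Let $F_\h$ and $G_\h$ be the corresponding functions of Proposition
\ref{quasi}.

By Weyl's law, the second operator has $(V+o(1))\h^{-n}$ eigenvalues within
$O(\h)$ of $[E,2E]$, where $V=(2\pi)^{-n}\Vol\{E\le\wt H\le2E\}$. Of these,
$(|Y|+o(1))\h^{-n}$ are assigned to points of $\Lambda_\h(Y)$. Since the spectra
agree, all but $(\eta+o(1))\h^{-n}$ of the $k\in\Lambda_\h(X)$ have a partner,
where
\[
\eta=V-|Y|=O(E^\infty)
\]
by (\ref{small}).

The map $(B_1,\dots,B_m)$ has a smooth left inverse, $\rho$, on a neighborhood
of the convex set $\Sigma=\{J\ge0,\ \frac12\le u\cdot J\le3\}$. In $C^1(\Sigma)$
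we have
\[
(\cD^jK)(EJ)=\sum_{i=1}^m i^jE^iB_i(J)+O(E^{m+1}),\qquad0\le j<m,
\]
and the same holds for $\wt K$. Invert the Vandermonde matrix $(i^j)$, divide
the $i$-th component by $E^i$, and apply $E\rho$. This defines a smooth map
$\rho_E$ for which
\[
R=\rho_E(F_\h,\cD F_\h,\dots,\cD^{m-1}F_\h),\qquad
\wt R=\rho_E(G_\h,\cD G_\h,\dots,\cD^{m-1}G_\h)
\]
differ from the identity, at $\h=0$, by $O(E)$-Lipschitz maps on $E\Sigma$. For
small $E$, and then small $\h$, the maps $R-\id$ and $\wt R-\id$ are thus
$\frac19$-Lipschitz near $X$ and $Y$ respectively.

Along the sequence of Proposition \ref{tangent}, every $N$-coincidence
satisfies $R(\h k)=\wt R(\h l)+O(\h^2)$. By (\ref{lip2}), Lemma \ref{identity}
applies to the set of all $N$-coincidences. So for each $x\in X$ outside a set
of measure $O(E^\infty)$ there is a $y\in Y$ with
\[
K(x)=\wt K(y),\qquad x\cdot\nabla K(x)=y\cdot\nabla\wt K(y),\qquad
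\nabla K(x)=\nabla\wt K(y).
\]
By Lemma \ref{legendre}, almost every such $x$ belongs to
\[
\cA_*=\{I\in\cA\cap\wt\cA:\ K-\wt K\text{ is flat at }I\}.
\]
Summing over dyadic values of $E$, we see that $\cA_*$ satisfies (\ref{small}).
The theorem follows, with $\kappa=\wt\chi\circ\chi^{-1}$ and with $\cK$ the image
under $\chi$ of the tori over $\cA_*$. \qed

\section{Coincidences at a single value of $\h$}\label{sec:det}

We need a substitute for Proposition \ref{tangent} that does not involve
varying $\h$. Write
\[
J^m_G(y,w)=\Bigl(\frac{d^j}{dt^j}G(y+tw)\Big|_{t=0}\Bigr)_{0\le j\le m},
\qquad e=e_n=(0,\dots,0,1).
\]

\begin{theorem}\label{Lines}
In the setting of \S\ref{sec:coin}, assume that $\partial_nF\ne0$ on $X$ and
that $G$ satisfies {\rm(N1)} at each point of $Y$. There is a $C_0$, and for
each $m$ there is an $N$, with the following property. For small $\h$, and for
all $k$ outside an exceptional set of $O(\h^{-n+1/6})$ points, every
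$N$-coincidence $(k,l)$ satisfies
\begin{equation}\label{jets}
J^m_{F_\h}(\h k,e)=J^m_{G_\h}(\h l,w)+O(\h^2)
\end{equation}
for some $w$ with $|w|\le C_0$.
\end{theorem}

We use the Yomdin--Gromov lemma (see \cite{PW}): a semialgebraic subset of a
fixed ball, of dimension $\le j$, is the union of the images of boundedly many
maps defined on $(0,1)^j$ with $C^s$ norm $O(1)$. The bound depends only on $s$
and on the \emph{complexity} of the set, that is, the number and the degrees of
the polynomials defining it.

If (N1) holds for one $r$, it holds for all larger $r$ and at all nearby
points. So we may use the same $r$ on all of $Y$. Covering $Y$ by finitely many
balls, we may assume that $\h l$ lies in a ball $U$ such that, on the
concentric ball $3U$, the $r$-jets of $G_\h$ stay at a fixed positive distance
from the jets excluded by (N1).

\begin{lemma}\label{osc}
Let $\sigma\subset2U$ be a semialgebraic arc of bounded complexity and of
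diameter $\varrho\le1$, lying on an algebraic curve of degree $\le d_n$. Then
the oscillation of $G_\h$ on $\sigma$ is at least $c\varrho^{r(r+1)}$.
\end{lemma}

\begin{proof}
Rescale $\sigma$ to diameter one and apply the Yomdin--Gromov lemma. In one of
the charts some coordinate, say the first, has derivative bounded away from
zero on an interval of length bounded below. Thus $\sigma$ contains an arc
$\{y^0+\varrho\psi(s):|s|\le c\}$, with $\psi(0)=0$, $\psi_1(s)=s$ and $\psi$
bounded in $C^{r+1}$.

Let $\epsilon$ be the oscillation, and put $f(s)=G_\h(y^0+\varrho\psi(s))$. By
interpolation, $f^{(i)}(0)=O(\epsilon^{1/(r+1)})$ for $1\le i\le r$. The
function
\[
G_\h(y)-\sum_{i=1}^r\frac{f^{(i)}(0)}{i!\,\varrho^i}\,(y_1-y_1^0)^i
\]
is constant to order $r$ along the arc. Hence
$\epsilon^{1/(r+1)}\varrho^{-r}\ge c$.
\end{proof}

We may also assume that $\h k$ lies in a small ball on which
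$|\partial_nF_\h|\ge c$. Fix $k_1,\dots,k_{n-1}$; all estimates below are
uniform in these integers. Extend
$t\mapsto F_\h(\h k_1,\dots,\h k_{n-1},t)$ to a diffeomorphism $\phi$ of $\bbR$,
with uniform bounds on the derivatives of $\phi^{\pm1}$, and put
$g=\phi^{-1}\circ G_\h$. Lemma \ref{osc} holds for $g$ as well. Each
$N$-coincidence gives a point $(\h k_n,\h l)$ of the set
\[
Z_N=\{(t,y)\in\h\bbZ^{n+1}:\ y\in U,\ |t-g(y)|\le C\h^N\}.
\]

\begin{lemma}\label{cover}
Let $\delta=1/(6n)$ and $1\le j\le n$. For each $a\ge1$ there is an $N$ such
that, for small $\h$, the $y$-coordinates of the points of $Z_N$ lie within
$\h^a$ of a union of $O(\h^{-(n-j)\delta})$ semialgebraic subsets of $2U$, of
dimension $\le j$ and of complexity bounded independently of $\h$.
\end{lemma}

\begin{proof}
For $j=n$ take $U$ itself. Assume the statement for some $j\ge2$ and all $a$;
we prove it for $j-1$.

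\smallskip\noindent\emph{Step 1: the points lie on a few varieties.}
Let $P$ be the number of monomials of degree $\le d$ in $j+1$ variables. Let
$b$ be the sum of the degrees of the first $P$ monomials in $j$ variables,
ordered by degree. Then $P\asymp d^{j+1}$ and $b\asymp P^{1+1/j}$. We can
therefore fix $d$, depending only on $n$ and $j$, so that $\delta b/j>dP$.

Apply the inductive hypothesis with the exponent $dP+1$, and take $N\ge dP+1$.
Parametrize the resulting sets by maps bounded in $C^{b+1}$. Divide each
parameter cube into $O(\h^{-\delta})$ cubes of side at most $\h^{\delta/j}$. This
splits $Z_N$ into $O(\h^{-(n-j+1)\delta})$ pieces. Each piece, $Z$, lies within
$O(\h^{dP+1})$ of the image of a small cube under a map $(g\circ\psi,\psi)$
that is bounded in $C^{b+1}$.

Choose $j+1$ of the $n+1$ coordinates and $P$ points of $Z$. Form the
determinant of the $P$ monomials in these coordinates, evaluated at these
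points. Expanding each column in a Taylor series on the small cube, we see that
the determinant is
\[
O(\h^{\delta b/j})+O(\h^{dP+1})=o(\h^{dP}).
\]
It is also an integer multiple of $\h^s$ for some $s\le dP$. So it vanishes.
Thus any $j+1$ coordinates satisfy, on $Z$, a non-trivial polynomial equation of
degree $\le d$. Together these equations define an algebraic set
$V\supset Z$, of dimension $\le j$, whose complexity depends only on $n$.

\smallskip\noindent\emph{Step 2: lowering the dimension.}
Take a cylindrical cell decomposition of $V$, with $t$ as the first coordinate.
Let $V'$ be the union of the cells of dimension $<j$ and of the frontiers
$\overline Q\setminus Q$ of the $j$-dimensional cells $Q$. Then $\dim V'<j$.

Each $j$-dimensional cell $Q$ projects homeomorphically onto an open subset of a
coordinate $j$-plane. Either $t$ is one of the $j$ coordinates, or $t$ is
constant on $Q$. Since $j\ge2$, we can vary one of these coordinates other than
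$t$, keeping the remaining ones fixed. This rules $Q$ by arcs on which $t$ is
constant. The complexity of these arcs depends only on $n$. We \emph{define}
$d_n$ to be a bound for the degrees of the algebraic curves containing their
$y$-projections, for all $j\le n$.

The $y$-projection of $Z$ has diameter $O(\h^{\delta/j})$. On a ball of
comparable radius that contains its $\h^{\delta/j}$-neighborhood, $g$ differs
by at most $\h^N$ from a Taylor polynomial $\hat g$ of bounded degree. So
$|t-\hat g(y)|<C_1\h^N$ on $Z$. Choose $\epsilon\in[C_1\h^N,2C_1\h^N]$ so that
\[
V''=V\cap\{|t-\hat g(y)|=\epsilon\}
\]
has dimension $<j$. Only finitely many values of $\epsilon$ have to be avoided.

Let $p\in Z\setminus V'$, and follow the arc of the ruling through $p$. If it
stays within $\h^a$ of $p$, it ends at a point of $V'$. Otherwise we stop when
it first reaches distance $\h^a$. By Lemma \ref{osc}, $g$ has by then varied by
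at least $c\h^{ar(r+1)}$, while $t$ has not changed. If $N>ar(r+1)$, the arc has
therefore met $V''$. In all cases $Z$ lies within $\h^a$ of $V'\cup V''$. Project
this set to the $y$-space and intersect it with $2U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Lines}]
We may assume $m\ge r$. Apply Lemma \ref{cover} with $j=1$ and $a=3$, and take
$N\ge m+5$. Then $Z_N$ lies within $O(\h^3)$ of $O(\h^{-1/6})$ curves
$(g\circ\psi,\psi)$, defined on $(0,1)$ and bounded in $C^2$. Divide $(0,1)$
into intervals of length $\epsilon\h^{2/3}$. If $p_1,p_2,p_3\in Z_N$ lie within
$O(\h^3)$ of the image of one interval, then
\[
|(p_2-p_1)\wedge(p_3-p_1)|\le C\epsilon^3\h^2+O(\h^3)<\h^2
\]
for a small fixed $\epsilon$. The components of this bivector belong to
$\h^2\bbZ$, so it vanishes. Hence $Z_N$ is a union of $O(\h^{-5/6})$ groups of
collinear points, each of diameter $O(\h^{2/3})$.

Call $k$ exceptional if one of its coincidences falls in a group with fewer
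than $m+4$ points. Summing over $k_1,\dots,k_{n-1}$ and over the finitely many
balls, we find $O(\h^{-n+1/6})$ exceptional points.

Let $(k,l)$ be a coincidence with $k$ not exceptional. Let
$(v_0,v)\in\bbR\times\bbR^n$ be a unit vector along its group, and put
\[
f(s)=F_\h(\h k+sv_0e)-G_\h(\h l+sv).
\]
Then $f=O(\h^N)$ at $m+4$ points that are at least $\h$ apart and lie within
$O(\h^{2/3})$ of $0$. The Lagrange polynomial of $f$ at these points has
coefficients $O(\h^{N-m-3})=O(\h^2)$. By Rolle's theorem, the $i$-th derivative
of the remainder is $O(\h^{2(m+4-i)/3})$ at $0$. Therefore
$f^{(i)}(0)=O(\h^2)$ for $i\le m$.

Condition (N1), applied to straight lines, shows that for $|v|\ge\frac12$ one
of the first $r$ derivatives of $G_\h(\h l+sv)$ at $s=0$ is bounded away from
zero. It follows that $|v_0|\ge1/C_0$ for small $\h$, with $C_0$ independent of
$m$. Now take $w=v/v_0$.
\end{proof}

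\section{The proof of Theorem \ref{Main}}

We first consider one KAM family $(\cC,F)$ for $M$ and one, $(\wt\cC,G)$, for
$\wt M$. Call $x\in\cC$ \emph{matched} if (\ref{comm}) holds for some
$y\in\wt\cC$ and some rational matrix $A$. Such an $A$ is invertible, because
the components of $\nabla F(x)$ are rationally independent. The functions
$\frac12F^2$ and $\frac12(G\circ A)^2$ have invertible Hessians. By Euler's
identity they satisfy the hypothesis of Lemma \ref{legendre} at $x$ and
$A^{-1}y$. There are countably many $A$, so \emph{almost every matched torus is
commensurable with a torus of $\wt\cC$}.

\begin{proposition}\label{rare}
Let $X\subset\cC$ be a compact set of unmatched points, and $Y\subset\wt\cC$ a
compact set of non-degenerate points. Let $F_\h$ and $G_\h$ be as in
\S\ref{sec:coin}, equal to $F$ and $G$ at $\h=0$. If $N$ is large, only
$o(\h^{-n})$ points of $\Lambda_\h(X)$ have a partner.
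\end{proposition}

\begin{proof}
The Hessian of $F$ vanishes nowhere. After splitting $X$ into finitely many
compact pieces and changing the basis of $\bbZ^n$, we may assume that
$|\partial_n^2F|\ge c$ on $X$. (The change of basis alters only the constant in
the definition of $\Lambda_\h$, which plays no role here.) Also
$\partial_nF\ne0$ on $X$, by the Diophantine condition. So Theorem \ref{Lines}
applies.

For $m\ge2$, the points $(\h l,w)$ in (\ref{jets}) approach the compact set
\[
W=\{(y,w):\ y\in Y,\ |w|\le C_0,\ |\partial_w^2G(y)|\ge c\}.
\]
On $W$ the vector $w$ is not a multiple of $y$, since $G$ is linear along rays.
The differential of $J^m_G$ at $(y,w)$ sends $(a,b)$ to the $m$-jet of
$(a+tb)\cdot\nabla G(y+tw)$. By (N2) and compactness, $J^m_G$ is an immersion at
all points of $W$ for some $m$. Fix this $m$ and the corresponding $N$. Cover
$W$ by finitely many open balls on each of which $J^m_{G_\h}$ is injective, with
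uniformly Lipschitz inverse.

Suppose the conclusion fails. Then for one of these balls, and along a sequence
$\h\to0$, at least $c'\h^{-n}$ coincidences satisfy (\ref{jets}) with $(\h l,w)$
in that ball. Any two of them satisfy $|l-l'|\le C|k-k'|+O(\h)$. Since these are
integer vectors, the error term can be dropped after increasing $C$. Lemma
\ref{rational} now produces a matched point in $X$, which is a contradiction.
\end{proof}

To prove the theorem, note that by Weyl's law $M$ and $\wt M$ have the same
dimension and volume. Put $V=(2\pi)^{-n}\Vol\{|\xi|\le1\}$. In each family of
$\cK$ choose a compact set $X_\alpha\subset\{F\le1\}$ of points that are not
matched with any family of $\wt\cK$. In each family of $\wt\cK$ choose a compact
set $Y_\beta\subset\{G\le1\}$ of non-degenerate points.

Apply Proposition \ref{quasi} to $\h^2\Delta$ on both manifolds, and take square
roots. This marks two sets of eigenvalues of $\h\sqrt\Delta$, counted with
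multiplicity and lying below $1+O(\h)$. Their sizes are
$(\sum|X_\alpha|+o(1))\h^{-n}$ and $(\sum|Y_\beta|+o(1))\h^{-n}$. An eigenvalue
that is marked twice gives a coincidence, so by Proposition \ref{rare} there are
only $o(\h^{-n})$ of these. Weyl's law now yields
\[
\sum|X_\alpha|+\sum|Y_\beta|\le V .
\]
We can make $\sum|Y_\beta|$ as close to $\wt\mu V$ as we wish. Hence the
unmatched tori, which form a conic Borel set, have measure at most $1-\wt\mu$.
The matched tori therefore have measure at least $\mu+\wt\mu-1$. \qed

\section{The nearly circular case}

The leading Bohr--Sommerfeld function of the unit disk, $F^0$, is defined on the
open quadrant by
\begin{equation}\label{disk}
F^0(x)=\lambda\quad\text{if}\quad x_1=\lambda\cos\varphi,\quad
\pi x_2=\lambda(\sin\varphi-\varphi\cos\varphi),\quad0<\varphi<\tfrac\pi2 .
\end{equation}
Differentiating, one finds $\nabla F^0=(\varphi,\pi)/\sin\varphi$. As before,
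$e=(0,1)$.

\begin{lemma}\label{trans}
{\rm(a)} $F^0$ satisfies {\rm(N1)} at every point.

{\rm(b)} If $F^0(x+te)=F^0(y+tw)$ for all small $t$, then $y=x$ and $w=e$.

{\rm(c)} If $(a+tb)\cdot\nabla F^0(x+te)=0$ for all small $t$, then $a=b=0$.
\end{lemma}

\begin{proof}
(a) Suppose a function with non-zero gradient is constant to order $r$ along a
regular arc in $\{Q=0\}$. Then $Q$ vanishes to order $r$ along the level curve of
the function. If we normalize $Q$, this property passes to limits of $r$-jets.
So if (N1) failed, some non-zero polynomial would vanish to all orders along a
level curve of $F^0$. It would then vanish on the curve (\ref{disk}) for a fixed
$\lambda$ and all real $\varphi$. But this curve meets every line $x_1=c$,
$0<c<\lambda$, in infinitely many points.

(b) Let $\lambda(t)$ be the common value and $\varphi(t)$ the angle associated
with $y+tw$. Put $p=w_1\varphi+\pi w_2$. Computing $d\lambda/dt$ in two ways, we
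find that $p>0$ and
\[
\pi^2\sin^2\varphi=p^2(1-x_1^2/\lambda^2).
\]
Since $\lambda$ is not constant, neither is $\varphi$, and so the line $y+tw$
misses the origin. Therefore
$\lambda(p\cos\varphi-w_1\sin\varphi)=\pi\det(y+tw,w)$ is a non-zero constant,
$c$. Eliminating $\lambda$, we obtain
\[
\pi^2\sin^2\varphi=p^2\bigl(1-c^{-2}x_1^2(p\cos\varphi-w_1\sin\varphi)^2\bigr).
\]
By analyticity this holds for all $\varphi$. Letting $\varphi\to\infty$ in
$2\pi\bbZ$ shows that $w_1=0$. The value $\varphi=\pi/2$ then gives $w_2=1$, so
that $c=\pi y_1$, and the value $\varphi=0$ gives $y_1=x_1$. Finally $y_2=x_2$,
because $\partial_2F^0>0$.

(c) Along $x+te$ we have $\pi t=x_1(\tan\varphi-\varphi)-\pi x_2$. The identity
reads $(a_1\varphi+\pi a_2)+t(b_1\varphi+\pi b_2)=0$, and $\tan\varphi$ is not a
rational function.
\end{proof}

\begin{proposition}\label{near}
Let $X_0$ be a compact convex subset of the open quadrant. Suppose that $F$ and
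$G$ are sufficiently $C^\infty$-close to $F^0$ on a fixed neighborhood of $X_0$,
and that $X,Y\subset X_0$. Then there are an $N$, and an exceptional set of
$O(\h^{-11/6})$ points, such that for small $\h$ the following holds. If $(k,l)$
and $(k',l')$ are $N$-coincidences, $k$ and $k'$ are not exceptional, and
$|k'-k|=1$, then $l'-l=k'-k$. If $G_\h=F_\h$, a non-exceptional $k$ has no
partner other than itself.
\end{proposition}

\begin{proof}
By Lemma \ref{trans}(c) and compactness, $J^m_{F^0}$ is an immersion near
$X_0\times\{e\}$ for large $m$. By (b), after increasing $m$, it is injective on
$X_0\times\{e\}$. So it has a smooth left inverse, $\rho$, near the closure of a
bounded convex open neighborhood $W$ of that set. If $F$ and $G$ are close to
$F^0$, the maps $R=\rho\circ J^m_{F_\h}$ and $\wt R=\rho\circ J^m_{G_\h}$ differ
from the identity by $\frac19$-Lipschitz maps on the parts of $W$ near
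$X\times\bbR^2$ and $Y\times\bbR^2$.

Consider the set of $(x,y,v_0,v)\in X_0\times X_0\times S^2$ for which $v_0=0$ or
$(y,v/v_0)\notin W$. It is compact. By (a) and (b), at no point of it is
$F^0(x+sv_0e)-F^0(y+sv)$ identically zero in $s$. So for some $m'\ge m$ the
$m'$-jet of this function is bounded away from zero on that set. This bound
persists under small perturbations of the functions and of $x,y$. So does (N1).

Apply Theorem \ref{Lines} with $m'$. By the previous paragraph, (\ref{jets})
forces $(\h l,w)\in W$, and it gives $R(\h k,e)=\wt R(\h l,w)+O(\h^2)$. The first
assertion now follows from (\ref{lip}) and (\ref{lip2}). For the second,
$\wt R=R$ and hence $\h l=\h k+O(\h^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Drum}]
Normalize the perimeter to be $2\pi$. For either boundary condition, the heat
invariants determine the area, the perimeter, the Euler characteristic and
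$\int\varkappa^2ds$, where $\varkappa$ is the curvature. Finitely many of them
bound any given Sobolev norm of $\varkappa$ (\cite{Me}; see \cite[\S2]{HZ}). So
$\wt\Omega$ is simply connected, and as $\Omega$ tends to the disk its curvature
stays bounded in $C^\infty$ and tends to $1$ in $L^2$. By interpolation, we may
assume that both domains are as $C^\infty$-close to the unit disk as we wish.

Fix a small $a>0$. We use the billiard versions of the results of \S2, which are
as follows (\cite{La}; see also \cite{Poe,CP,PT2}).

\smallskip
(i) If $\Omega$ is close enough to the disk, there are exact symplectic
coordinates $(\theta,I)\in\bbT\times(\frac a4,1-\frac a4)$ on part of the phase
annulus, a smooth function $S(I)$, and a compact set $\cA\subset[a,1-a]$ with
$|\cA|\ge1-3a$, with these properties. The billiard map agrees to infinite order
on $\bbT\times\cA$ with
\[
(\theta,I)\mapsto(\theta-S'(I),I).
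\]
For $I\in\cA$ the rotation number $\omega=-S'(I)/2\pi$ is uniformly Diophantine,
and $S-IS'$ is the mean length of a chord, that is, $-\beta_\Omega(\omega)$. As
$\Omega$ tends to the disk, $S$ tends in any given $C^r$ norm to
$S^0(I)=2(\sqrt{1-I^2}-I\arccos I)$.

\smallskip
(ii) There is a smooth real function $S(I,\h)$, with $S(I,0)=S(I)$, such that the
following holds. Let $k\in\bbZ^2$ and $\lambda\gg1$ satisfy
\begin{equation}\label{quant}
\lambda S(k_1/\lambda,1/\lambda)=2\pi k_2,\qquad\dist(k_1/\lambda,\cA)=O(1/\lambda).
\end{equation}
Then there is a quasimode with frequency $\lambda$ and error
$O(\lambda^{-\infty})$, which satisfies the boundary condition and is
microlocalized on rays turning in the positive direction. Its complex conjugate
is microlocalized on the reversed rays. So $\sqrt\Delta$ has two eigenvalues
within $O(\lambda^{-\infty})$ of $\lambda$.

\smallskip
Define $F_\h(x)$ by $F_\h S(x_1/F_\h,\h/F_\h)=2\pi x_2$. The equation in
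(\ref{quant}) then reads $\h\lambda=F_\h(\h k)$, and $F$ is close to $F^0$. Let
\[
X=\{x:\ a\le F(x)\le1,\ x_1/F(x)\in\cA\}.
\]
Define $G_\h$ and $Y$ in the same way from the data $\wt S,\wt\cA$ of
$\wt\Omega$. In the variables $\lambda=F(x)$ and $I=x_1/F(x)$,
\begin{equation}\label{meas}
dx=(2\pi)^{-1}(S-IS')\,\lambda\,d\lambda\,dI .
\end{equation}
For the disk $S-IS'=2\sqrt{1-I^2}$, so $\{F^0\le1\}$ has area $\frac18$. Hence
$|X|$ and $|Y|$ are $\frac18-O(a)$.

By the last assertion of Proposition \ref{near}, after we discard $o(\h^{-2})$
points, the values $F_\h(\h k)$, $k\in\Lambda_\h(X)$, are separated by a fixed
power of $\h$. By (ii) they account for $(2|X|+o(1))\h^{-2}$ different
eigenvalues of $\h\sqrt\Delta$, counted with multiplicity. The same holds for
$Y$. By Weyl's law and the isoperimetric inequality, there are at most
$(\frac14+o(1))\h^{-2}$ eigenvalues below $1+O(\h)$. So all but
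$(\frac18-|Y|+o(1))\h^{-2}$ of the $k$ have a partner.

Proposition \ref{near} and Lemma \ref{identity} now show that, for $x\in X$
outside a set of measure $O(a)$, there is a $y\in Y$ with $F(x)=G(y)$ and
$\nabla F(x)=\nabla G(y)$. Apply Lemma \ref{legendre} to $\frac12F^2$ and
$\frac12G^2$. For almost every such $x$, the point $I=x_1/F(x)$ lies in
\[
\cA_*=\{I\in\cA\cap\wt\cA:\ S-\wt S\text{ is flat at }I\}.
\]
By (\ref{meas}), $|\cA_*|\to1$ as $a\to0$. Since $-S'/2\pi$ is $C^1$-close to
$\pi^{-1}\arccos I$, the measure of $\mathcal W=-S'(\cA_*)/2\pi$ tends to
$\frac12$. By (i), the $\beta$-functions agree on $\mathcal W$, and identifying
the two systems of coordinates $(\theta,I)$ gives the conjugacy.
\end{proof}

\section{The resonant zones}\label{sec:example}

We conclude by showing that the spectrum does not determine the flow between the
tori.

\begin{theorem}
For each $n\ge2$ there are two wells on $\bbR^n$ that satisfy the hypotheses of
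Theorem \ref{Well} and are unitarily equivalent for every $\h$, but for which no
germ of a symplectomorphism at the minimum satisfies $\wt H\circ\kappa=H$.
\end{theorem}

\begin{proof}
Choose a smooth $K(I)$, positive on $[0,\infty)^n\setminus0$ and linear at
infinity, whose Taylor series satisfies the hypotheses with $B_2$ positive
definite. Since $\nabla K$ is a local diffeomorphism at $0$, there are points
$I^j\to0$ in the open orthant, and primitive vectors $\nu_j\in\bbZ^n$, with
$\nu_j\cdot\nabla K(I^j)=0$. Choose the signs so that $u\cdot\nu_j>0$. Near $I^j$
write $I=c+s\nu_j$, with $c$ on the hypersurface $\nu_j\cdot\nabla K=0$.

Put $z_j(I)=a_j(c)b_j(s)$. Here $b_j\ge0$ is a cutoff equal to one near $0$. The
function $a_j$ is supported in a small ball, is positive on one open half of the
ball and negative on the other, and is flat at all its zeros. Thus $|z_j|$ is
smooth. We take the $a_j$ very small, and the supports so small that the $z_j$
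live in disjoint energy intervals. Let
\[
H=K+\sum_jz_j\cos(\nu_j\cdot\theta),\qquad
\wt H=K+\sum_j|z_j|\cos(\nu_j\cdot\theta).
\]

Let $T_\nu$ be the product of creation and annihilation operators that sends the
Hermite function $|k\rangle$ to a non-negative multiple of $|k+\nu\rangle$. Its
principal symbol is $t_\nu(I)e^{i\nu\cdot\theta}$, with $t_\nu>0$ on the open
orthant. Quantize $H$ as
\[
K(\hat I)+\operatorname{Re}\sum_jT_{\nu_j}\,(z_j/t_{\nu_j})(\hat I),
\]
and $\wt H$ in the same way. If the $a_j$ decrease fast enough, both operators
are wells. Their matrices in the Hermite basis are real, and differ only in the
signs of off-diagonal entries. Draw an arrow from $k$ to $k+\nu_j$ for each
non-zero off-diagonal entry. At most one arrow leaves each vertex, and
$u\cdot k$ increases along arrows, so the graph has no cycles. The two matrices
are therefore conjugate by a diagonal matrix of signs.

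In the $j$-th energy interval, consider the set of recurrent points at which the
differential of the flow grows exponentially. A symplectomorphism $\kappa$ as in
the statement would carry this set for $H$ onto the one for $\wt H$, for all
large $j$. The flow of $H$ preserves $c$. In terms of $\phi=\nu_j\cdot\theta$ it
reduces to a system with one degree of freedom,
\[
\dot s=z_j\sin\phi,\qquad\dot\phi=\partial_sK+\partial_sz_j\cos\phi .
\]
When $a_j(c)\ne0$ the only equilibria are $s=0$, $\phi\in\{0,\pi\}$, because
$\partial_s^2K>0$ and $a_j$ is small. The hyperbolic one is that for which
$a_j(c)\cos\phi>0$. At all other recurrent points the growth is polynomial. So
for $H$ our set is
\[
\{s=0,\ a_j>0,\ \phi=0\}\cup\{s=0,\ a_j<0,\ \phi=\pi\},
\]
and its closure has two components. For $\wt H$ it is
$\{s=0,\ a_j\ne0,\ \phi=0\}$, and its closure is connected. Hence $\kappa$ cannot
exist.
\end{proof}

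\end{document}
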